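\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{rmrk}{Remark}[section]

\begin{document}

\title{Gaussian fluctuations in the sedimentation of rigid spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ identical rigid spheres of radius $R$ settling in a Stokes fluid, with the exact many-body hydrodynamic interaction and without inertia or noise. The initial positions are independent and $N^2R^3\to0$, which is the range where such positions produce no overlap. On every bounded time interval, we prove that the fluctuations of the empirical measure around the solution of the transport-Stokes equation converge to a Gaussian solution of the linearized equation. We then determine the joint law of all the particles up to an error which vanishes in total variation: it is the product law corrected by an explicit two-body weight. We deduce the limit law of the velocity fluctuations and the asymptotic independence of any $o(N)$ particles.
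\end{abstract}
\maketitle

\section*{Introduction}
A cloud of small heavy particles in a viscous fluid drives a flow which in turn carries the particles. When the cloud is dilute and inertia plays no role, its density $\rho$ and the fluid velocity $u$ are described by the transport-Stokes system
\begin{equation}\label{TS}
\left\{\begin{array}{rcl}
\partial_t\rho+u\cdot\nabla\rho&=&0,\\
-\Delta u+\nabla p&=&\rho g,\\
\div u&=&0.
\end{array}\right.
\end{equation}
Here $g$ is a unit vector, and the frame falls at the speed of an isolated particle. The regime of negligible interactions was identified in \cite{JO}. System \eqref{TS} was derived from the motion of $N$ rigid spheres in \cite{Hofer}, for minimal distances of order $N^{-1/3}$, and in \cite{Mecherbet}, for minimal distances down to the order $N^{-1/2}$. We refer to \cite{HS} for the correction due to Einstein's viscosity and to \cite{Pairs} for clouds made of close pairs.

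The fluctuations of a random cloud are a classical problem in the physics of suspensions, see the review \cite{GH}. Caflisch and Luke \cite{CL} computed the variance of the particle velocities under the hypothesis that the positions are independent. The rigorous theory of \cite{DG} also prescribes the law of the positions, and so does the central limit theorem of \cite{HJ} for the flow past fixed spheres. In a falling cloud, however, only the initial law can be prescribed. Later correlations are produced by the motion.

For particles interacting through a pair kernel, the dynamical problem is well understood. A central limit theorem for smooth kernels goes back to \cite{BH}. Square integrable kernels were reached in \cite{BDJ} for the mean-field limit, and fluctuations for singular kernels are treated in \cite{DJ}. These two works rely on the hierarchy associated with a binary interaction. The velocity of a rigid sphere is not a sum of pair terms, and to our knowledge no central limit theorem is available for this dynamics. Moreover, independent positions have a minimal distance of order $N^{-2/3}$, which is below the thresholds of \cite{Hofer,Mecherbet,HS}.

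The first result of this paper is such a central limit theorem, see Theorem \ref{thm1}. The second result is an asymptotic formula, in total variation, for the law of the whole cloud, see Theorem \ref{thm2}. It shows that the Gaussian field accounts for all the correlations that the motion creates, including those at the scale of neighbouring particles.

We now describe the microscopic model. The particles are disjoint closed balls $B_i=\overline B(X_i,R)$, $1\le i\le N$. The fluid velocity $u^N\in\dot H^1(\R^3)$ solves
\begin{equation}\label{stokes}
\left\{\begin{array}{ll}
-\Delta u^N+\nabla p^N=0,\quad \div u^N=0&\text{ outside }\bigcup_iB_i,\\[2pt]
u^N=U_i+\omega_i\times(x-X_i)&\text{ in }B_i.
\end{array}\right.
\end{equation}
The linear and angular velocities are determined by the balance of forces and torques
\begin{equation}\label{balance}
\int_{\partial B_i}\Sigma n=-\frac gN,\qquad\int_{\partial B_i}(x-X_i)\times\Sigma n=0,
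\end{equation}
where $\Sigma=\nabla u^N+(\nabla u^N)^\top-p^N\mathbb I$ and $n$ points into the fluid. An isolated sphere has velocity $V_N=g/(6\pi NR)$. In the falling frame, the configuration $X=(X_1,\dots,X_N)$ therefore evolves by
\begin{equation}\label{ode}
\dot X_i=U_i(X)-V_N.
\end{equation}

\subsection{Assumptions and main results}
Let $T>0$ and let $\rho_0\in C^2_c(\R^3)$ be a probability density. We assume that
\begin{equation}\label{hyp}
X(0)\text{ has law }\rho_0^{\otimes N},\qquad N^2R^3\underset{N\to\infty}{\longrightarrow}0.
\end{equation}
\begin{rmrk}
The expected number of overlapping pairs at time $0$ is of order $N^2R^3$, which explains the second condition. It includes the usual scaling where $NR$ is constant. For larger radii the initial law has to be conditioned on the absence of overlaps, and we make no claim in that case.
\end{rmrk}
Let $\Phi(x)=\frac1{8\pi}\big(\frac{\mathbb I}{|x|}+\frac{x\otimes x}{|x|^3}\big)$ be the Oseen tensor and let $K=\Phi g$. We denote by $\rho_t$ and $u_t=K*\rho_t$ the solution of \eqref{TS}. The fluctuation field is
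\[
\eta^N_t=\sqrt N\Big(\frac1N\sum_i\delta_{X_i(t)}-\rho_t\Big).
\]
Linearizing \eqref{TS} gives
\begin{equation}\label{lin}
\partial_t\eta+u\cdot\nabla\eta+(K*\eta)\cdot\nabla\rho=0.
\end{equation}
We use this equation through its adjoint. For $s\le t$ and $\psi\in L^2(\rho_t)$, let $P_{s,t}\psi=\psi_s$, where
\begin{equation}\label{dual}
\partial_s\psi_s+u_s\cdot\nabla\psi_s=\mathcal A_s\psi_s,\qquad\psi_t=\psi,
\end{equation}
and
\[
\mathcal A_s\psi(y)=\int\psi(x)\,\nabla\rho_s(x)\cdot\big(K(x-y)-u_s(x)\big)\,dx.
\]
Let $H_t$ be the space of functions of mean zero in $L^2(\rho_t)$. We check in Appendix \ref{appA} that $P_{s,t}$ fixes the constants and is an isomorphism from $H_t$ onto $H_s$.

\begin{thrm}\label{thm1}
Assume \eqref{hyp}. With probability tending to one, \eqref{ode} has a unique solution on $[0,T]$ and the balls remain disjoint. For all $t\le T$ and $\psi\in L^2(\rho_t)$,
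\begin{equation}\label{main}
\langle\eta^N_t,\psi\rangle-\langle\eta^N_0,P_{0,t}\psi\rangle\longrightarrow0\quad\text{in probability}.
\end{equation}
Consequently, for finitely many times $t_a\le T$ and functions $\psi^a\in H_{t_a}$, the vector $(\langle\eta^N_{t_a},\psi^a\rangle)_a$ converges in law to a centred Gaussian vector with covariance
\[
\int (P_{0,t_a}\psi^a)(P_{0,t_b}\psi^b)\,\rho_0\,dx.
\]
\end{thrm}
In other words, the limit solves \eqref{lin} and starts from the centred white noise of intensity $\rho_0$. On the exceptional event in Theorem \ref{thm1}, positions and velocities may be given arbitrary values.

The covariance at time $t$ is the operator $C_t=P_{0,t}^*P_{0,t}$ on $H_t$. The operator $\mathrm{Id}-C_t^{-1}$ is symmetric and Hilbert--Schmidt, see Appendix \ref{appA}. We denote its kernel by $k_t\in H_t\otimes H_t$ and its eigenvalues by $\lambda_n<1$, and we set
\[
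c_t=\frac12\sum_n\big(\lambda_n+\log(1-\lambda_n)\big).
\]
Let $F^N_t$ be the law of $X(t)$, and let $\|\cdot\|$ be the total variation norm of measures.

\begin{thrm}\label{thm2}
Assume \eqref{hyp}. For every $t\le T$,
\[
\lim_{A\to\infty}\limsup_{N\to\infty}\Big\|F^N_t-\min\Big\{A,\exp\Big(c_t+\frac1N\sum_{i<j}k_t(x_i,x_j)\Big)\Big\}\rho_t^{\otimes N}\Big\|=0.
\]
\end{thrm}

\begin{crllr}\label{cor}
Assume \eqref{hyp} and let $t\le T$.
\begin{enumerate}
\item[(i)] If $n=o(N)$, the total variation distance between the law of $(X_1(t),\dots,X_n(t))$ and $\rho_t^{\otimes n}$ tends to zero.
\item[(ii)] We have $\|F^N_t-\rho_t^{\otimes N}\|\to\E|Z-1|$. Here $Z=\exp(c_t+\frac12\sum_n\lambda_n(W_n^2-1))$ and the $W_n$ are independent standard Gaussian variables.
\item[(iii)] The couple $\big(X_1(t),\sqrt N(\dot X_1(t)-u_t(X_1(t)))\big)$ converges in law to $(x,v)$, where $x$ has law $\rho_t$ and, given $x$, the vector $v$ is centred Gaussian with
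\[
\E[v_av_b\,|\,x]=\langle C_tK_{x,a},K_{x,b}\rangle_{H_t},\qquad K_x=K(x-\cdot)-u_t(x).
\]
\end{enumerate}
\end{crllr}
\begin{rmrk}
Since $C_t$ is bounded and invertible, the limit variance in (iii) is comparable to its value for independent positions. Thus the motion does not screen the fluctuations of Caflisch and Luke on bounded time intervals. The limit in (ii) is positive for small $t>0$, see Remark \ref{nontrivial}. Hence the two-body weight in Theorem \ref{thm2} cannot be dropped.
\end{rmrk}

The proofs follow the logarithm $L$ of the density of $F^N_t$ with respect to $\rho_t^{\otimes N}$ along a trajectory. We stop the trajectory when $|L|$ reaches a fixed level or when the configuration becomes too crowded. Before that time, every expectation is bounded by a constant times its value for independent positions. To close the argument we need the divergence of the vector field \eqref{ode} on $\R^{3N}$ to be small after summation over all the particles. This is the main hydrodynamic estimate, see Proposition \ref{divergence}. The contribution of one sphere in a close pair need not be small, but it cancels with that of its partner at every order of the method of reflections.

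Several ingredients come from earlier work. We use the variational form of the method of reflections, see \cite{Luke,Hofer,HoferR}. Two close spheres are treated as one unit in \cite{Pairs}, and the distance to the second nearest neighbour is the controlled quantity in \cite{HS2}. The two cancellations of the kernel which drives $L$ are those of the relative entropy method \cite{JW}. For interacting diffusions, central limit theorems were obtained from likelihood ratios and quadratic statistics in \cite{Sznitman,ST}. Close encounters are excluded by a flux estimate, as for point vortices \cite{MP}. The end of the proof of Theorem \ref{thm2} is a contiguity argument in the sense of Le Cam \cite[Chapter 6]{vdV}. For statements like Corollary \ref{cor}(i) in other mean-field models, see \cite{BZ}.

\subsection{Outline of the paper}
Section \ref{s1} concerns one sphere. In Section \ref{s2} we write the particle velocities as sums over paths. Section \ref{s3} contains the estimates for the velocities and their divergence. In Section \ref{s4} we prove that $L$ is bounded in probability. Sections \ref{s5} and \ref{s6} contain the proofs of the main results. The appendices collect facts on the limit equation and on quadratic statistics.

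\subsection{Notations}
We write $d_{ij}=|X_i-X_j|$, $\ell=\log N$ and $Q_t=\rho_t^{\otimes N}$. The integral of $f$ against $Q_t$ is $Q_t[f]$, while $\P$ and $\E$ refer to the random initial configuration. For a function $k$ of two variables we set
\[
I^N(k)=\frac1N\sum_{i\ne j}k(X_i,X_j).
\]
Constants implied by $\lesssim$ depend only on $\rho_0$ and $T$, and $N$ is always large. Since $\rho_t$ is bounded, we have for $0<r<1/2$
\begin{equation}\label{int}
\sup_x\int_{|x-y|\ge r}\frac{\rho_t(y)}{|x-y|^p}\,dy\lesssim
\begin{cases}1&\text{if }p=2,\\ |\log r|&\text{if }p=3,\\ r^{3-p}&\text{if }p=4,5,6.\end{cases}
\end{equation}

\section{One sphere in an ambient flow}\label{s1}
Let $\mathcal V$ be the space of divergence free fields in $\dot H^1(\R^3)$, with the scalar product $(w,z)=\int\nabla w:\nabla z$. The solution of \eqref{stokes}--\eqref{balance} is the unique $u^N\in\mathcal V$ which is rigid in each ball and satisfies
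\begin{equation}\label{weak}
(u^N,z)=\frac1N\sum_ig\cdot z(X_i)\quad\text{for all $z\in\mathcal V$ which are rigid in each ball}.
\end{equation}
Let $B=\overline B(0,R)$, and let $[z]_B$ be the mean of $z$ over $\partial B$. The flow of an isolated sphere is $w^0(x)=\frac1N[K(x-\cdot)]_B$. It is even and satisfies $(w^0,z)=\frac1Ng\cdot[z]_B$ for all $z\in\mathcal V$. By Stokes' formula,
\begin{equation}\label{w0}
w^0=V_N\text{ in }B,\qquad w^0=\frac1N\Big(K+\frac{R^2}6\Delta K\Big)\text{ outside }B.
\end{equation}
For a divergence free field $w\in C^1(B)$, let $Sw$ be the element of least norm in $\mathcal V$ such that $w+Sw$ is rigid in $B$.

\begin{lmm}\label{one}
The operator $S$ is well defined, linear, and commutes with $w\mapsto w(-\,\cdot)$. The field $Sw$ is orthogonal to every $z\in\mathcal V$ which is rigid in $B$, and $[Sw]_B=0$. Moreover $\|\nabla Sw\|_{L^2}\lesssim R^{3/2}\|\nabla w\|_{L^\infty(B)}$ and
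\begin{equation}\label{decay}
|\nabla^nSw(x)|\lesssim\frac{R^3}{|x|^{2+n}}\|\nabla w\|_{L^\infty(B)},\qquad|x|\ge2R,\quad n=0,1,2.
\end{equation}
\end{lmm}
\begin{proof}
By scaling and the Bogovskii operator \cite[Section III.3]{Galdi}, the field $w-w(0)$ has an extension $Ew\in\mathcal V$ with $\|\nabla Ew\|_{L^2}\lesssim R^{3/2}\|\nabla w\|_{L^\infty(B)}$. Then $-Sw$ is the projection of $Ew$ onto the orthogonal complement of the fields which are rigid in $B$. This gives existence, linearity, orthogonality and the energy bound. The symmetry follows from uniqueness. Testing against $w^0$, with $g$ replaced by an arbitrary vector, gives $[Sw]_B=0$.

Let $f$ be a smooth vector field with compact support outside $B$, and let $z=\Phi*f$. The field $z-Ez$ is constant in $B$. Therefore
\[
\Big|\int Sw\cdot f\Big|=|(Sw,z)|=|(Sw,Ez)|\lesssim R^3\|\nabla w\|_{L^\infty(B)}\|\nabla z\|_{L^\infty(B)}.
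\]
Outside $B$, the field $Sw$ solves the Stokes equations and is smooth. We obtain \eqref{decay} by letting $f$ tend to a derivative of order $n$ of a Dirac mass at $x$.
\end{proof}

\section{The method of reflections}\label{s2}
\subsection{Expansion along paths}
A \emph{path} is a sequence $\gamma=(i_0,\dots,i_k)$ of particles in which consecutive entries differ. Its \emph{legs} are the vectors $y_q=X_{i_q}-X_{i_{q-1}}$, $1\le q\le k$. We write $\gamma\to i$ if $k\ge1$ and $i_k=i$. Let $S_i$ be the operator $S$ translated to $B_i$. We define
\[
w_{(i)}=w^0(\cdot-X_i),\qquad w_{(i_0,\dots,i_k)}=S_{i_k}w_{(i_0,\dots,i_{k-1})},\qquad v_\gamma=[w_{(i_0,\dots,i_{k-1})}]_{B_{i_k}}.
\]
By translation invariance $v_\gamma=f_k(y_1,\dots,y_k)$, where $f_k$ is a smooth function on the set where all $|y_q|>3R$. For a large absolute constant $C_1$, we introduce the weights
\[
a(r)=\frac{C_1}{Nr^2},\qquad m(r)=\frac{C_1R^3}{r^3},\qquad\pi(\gamma)=a(|y_1|)\prod_{q=2}^km(|y_q|).
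\]

\begin{lmm}\label{paths}
We have $f_1=\frac1N(K+\frac{R^2}3\Delta K)$. For all $k\ge1$ and $1\le q\le k$,
\begin{gather}
|f_k|\le|y_k|\,\pi(\gamma),\qquad|\nabla_{y_q}f_k|\le\frac{|y_k|}{|y_q|}\,\pi(\gamma),\label{fk}\\
\div_{y_k}f_k=0,\qquad f_k(-y_1,\dots,-y_k)=f_k(y_1,\dots,y_k).\label{sym}
\end{gather}
\end{lmm}
\begin{proof}
The formula for $f_1$ follows from \eqref{w0} and the mean value formula for the biharmonic function $K$. By \eqref{w0}, \eqref{decay} and induction, the gradient of $w_{(i_0,\dots,i_{k-1})}$ on $B_{i_k}$ is bounded by $\pi(\gamma)$. Using the bound on the field itself at the last step gives the estimate for $f_k$. Differentiating in $y_q$ replaces the field $w_{(i_0,\dots,i_{q-1})}$ by one of its derivatives, which is again divergence free. This costs a factor $|y_q|^{-1}$ and proves \eqref{fk}. The first identity in \eqref{sym} holds because $w_{(i_0,\dots,i_{k-1})}$ is divergence free. The second holds because $w^0$ is even and $S$ commutes with the reflection.
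\end{proof}

\begin{prpstn}\label{series}
On the open set where $\min_{i\ne j} d_{ij}>3R$ and $\max_i\sum_{j\ne i}m(d_{ij})<1$, we have
\begin{equation}\label{expansion}
U_i-V_N=\sum_{\gamma\to i}v_\gamma,
\end{equation}
and the series converges locally in $C^1$.
\end{prpstn}
\begin{proof}
The sum of $\pi(\gamma)$ over the paths with $k$ legs decays geometrically in $k$. By \eqref{fk} this gives the convergence in $C^1$. By Lemma \ref{one} it also gives the convergence of $w=\sum_\gamma w_\gamma$ in $\mathcal V$, where paths with $k=0$ are included. For each $i$,
\[
w=w_{(i)}+\sum_{\gamma\text{ not ending at }i}(w_\gamma+S_iw_\gamma),
\]
so $w$ is rigid in $B_i$. The fields $w_\gamma$ with $k\ge1$ are orthogonal to the test functions in \eqref{weak}. Hence $w$ satisfies \eqref{weak} and $w=u^N$. Taking the mean over $\partial B_i$ yields \eqref{expansion}.
\end{proof}

We call a path \emph{binary} if it visits exactly two particles. For given $i\ne j$ and $k$, there are two binary paths on $\{i,j\}$ with $k$ legs, one ending at $i$ and one at $j$. Their legs are opposite. Hence \eqref{sym} gives the following property.
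\begin{equation}\label{binary}
\text{The binary paths on $\{i,j\}$ add the same function of $X_i-X_j$ to $U_i$ and to $U_j$.}
\end{equation}

\subsection{Admissible configurations}
We use the two lengths
\[
d_*=\max\big\{(RN^{-2/3})^{1/2},\,N^{-2/3}\ell^{-1}\big\},\qquad D=N^{-6/11}.
\]
By \eqref{hyp}, we have $R/d_*\to0$ and $N^2d_*^3\to0$. Let $G$ be the open set of configurations such that, for all distinct $i,j,l$,
\begin{equation}\label{G}
d_{ij}>d_*,\qquad\max(d_{ij},d_{il})>D,\qquad\tilde s_i:=\frac1N\sum_{n\ne i}\frac1{(d_{in}+D)^2}<N^{1/5}.
\end{equation}
In the rest of this section and in the next one, $X\in\overline G$. A leg is \emph{short} if its length is less than $D$, and \emph{long} otherwise. A particle $i$ is joined by a short leg to at most one other particle, which we call its \emph{partner} $i'$. We set
\[
s_i=\frac1N\sum_{j:\,d_{ij}\ge D}\frac1{d_{ij}^2}\le4N^{1/5},\qquad\sigma=N^{1/3}\ell^2.
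\]
If $j\notin\{i,i'\}$ then $D\le d_{ij}\le2d_{i'j}$, so that $s_{i'}\le4s_i$. A ball of radius $r\ge D$ contains $O(r^3/D^3)$ centres. Treating the partner separately, we obtain
\begin{equation}\label{rows}
\sum_{j\ne i}a(d_{ij})\lesssim\sigma,\qquad\sum_{j:\,d_{ij}\ge D}m(d_{ij})\lesssim\theta':=\frac{R^3\ell}{D^3},\qquad\sum_{j\ne i}m(d_{ij})\le\theta,
\end{equation}
where $\theta=O(R^3d_*^{-3}+\theta')\to0$. Note that
\begin{equation}\label{gain}
\sigma\theta'\le N^{-1/33}\ell^3\longrightarrow0.
\end{equation}
In particular, Proposition \ref{series} applies on a neighbourhood of $\overline G$.

\begin{lmm}\label{sums}
Let $k(\gamma)$ be the number of legs of $\gamma$. For every $i$,
\[
\sum_{\substack{\gamma\to i\\ \gamma\text{ has a long leg}}}k(\gamma)\pi(\gamma)\lesssim1+s_i,\qquad\sum_{\gamma\to i}\pi(\gamma)\lesssim1+\frac1N\sum_{j\ne i}\frac1{d_{ij}^2}\lesssim\sigma.
\]
\end{lmm}
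\begin{proof}
We sum successively over $i_0,\dots,i_{k-1}$ using \eqref{rows}. The paths with a long leg of index at least $2$ contribute $O(\sum_{k\ge2}k^2\sigma\theta'\theta^{k-2})=O(1)$ to the first sum. If only the first leg is long, then $i_1\in\{i,i'\}$, and these paths contribute $O(\sum_kk\theta^{k-1}s_i)$. The paths without a long leg contribute $O(a(d_{ii'}))$ to the second sum.
\end{proof}

\section{Estimates for the velocities and their divergence}\label{s3}
All the estimates of this section are uniform in $t\le T$. We set $\xi_t=\nabla\rho_t/\rho_t$ where $\rho_t>0$, and $\xi_t=0$ elsewhere. According to Appendix \ref{appA}, $\int|\xi_t|^2\rho_t\lesssim1$.

\subsection{Estimates for the remainder}
We define $r_i$ by
\begin{equation}\label{ri}
U_i-V_N=\frac1N\sum_{j\ne i}K(X_i-X_j)+r_i.
\end{equation}
\begin{prpstn}\label{remainder}
On $\overline G$ we have $|r_i|\lesssim N^{-1/3}\ell^4$. Moreover
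\[
Q_t\Big[1_G\sum_i\big(1+|\xi_t(X_i)|\big)|r_i|\Big]\longrightarrow0.
\]
\end{prpstn}
\begin{proof}
Lemmas \ref{paths} and \ref{sums} give
\[
|r_i|\lesssim\sum_{j\ne i}\bigg(\frac{R^2}{Nd_{ij}^3}+\frac{R^3}{d_{ij}^2}\Big(1+\frac1N\sum_{l\ne j}\frac1{d_{jl}^2}\Big)\bigg).
\]
By \eqref{rows}, this is $O(R\sigma+NR^3\sigma^2)$, which proves the first claim. For the second, we integrate in $X_l$, $X_j$ and $X_i$ in this order, using \eqref{int}. The result is
\[
O\Big(NR^2\ell+N^2R^3+\frac{N^2R^3}{Nd_*}\Big),
\]
where the last term comes from $l=i$. All three terms tend to zero.
\end{proof}

\subsection{Estimates for the relative velocities}
\begin{prpstn}\label{relative}
On $\overline G$ we have $|U_i-V_N|\lesssim N$ and
\begin{align}
|U_i-U_j|&\lesssim d_{ij}(1+s_i)&&\text{if }d_{ij}\le2d_*,\label{rel1}\\
|U_i-U_j|&\lesssim N^{-1/3}\ell^4&&\text{if }d_{ij}\le2D.\label{rel2}
\end{align}
\end{prpstn}
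\begin{proof}
The first bound follows from \eqref{ri} and Proposition \ref{remainder}.

If $d_{ij}\le2d_*$ then $j=i'$. The paths without a long leg cancel in $U_i-U_j$ by \eqref{binary}. A path ending at $i$ or $j$ with a short last leg satisfies $|v_\gamma|\le d_{ij}\pi(\gamma)$. The paths with a long last leg come in couples $\gamma=(i_0,\dots,i_{k-1},i)$ and $(i_0,\dots,i_{k-1},j)$. Since $d_{ij}\le D/2$, the two contributions differ by $O(d_{ij}\pi(\gamma))$, by \eqref{fk}. Lemma \ref{sums} now gives \eqref{rel1}.

For \eqref{rel2} we use \eqref{ri}. The mutual terms cancel because $K$ is even. For $l\ne i,j$, the homogeneity of $K$ gives
\[
|K(X_i-X_l)-K(X_j-X_l)|\lesssim\frac{d_{ij}}{d_{il}d_{jl}}.
\]
The partners of $i$ and $j$ contribute $O(1/(Nd_*))$. The other particles contribute $O(D(s_i+s_j))=O(N^{-19/55})$. We conclude with Proposition \ref{remainder}.
\end{proof}

\subsection{Estimates for the divergence}
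We write $\div U=\sum_i\div_{X_i}U_i$.
\begin{prpstn}\label{divergence}
We have $Q_t\big[1_G\,|\div U|\big]\to0$.
\end{prpstn}
\begin{proof}
We differentiate \eqref{expansion} term by term. The binary paths cancel by \eqref{binary}. Every other path visits at least three particles, so it has a long leg.

Let $\gamma\to i$ be such a path. If $i$ does not occur among $i_0,\dots,i_{k-1}$, then $\div_{X_i}v_\gamma=0$ by \eqref{sym}. Otherwise $k\ge3$, and we let $p<k$ be the largest index with $i_p=i$. We call $(i_p,\dots,i_k)$ the \emph{loop} of $\gamma$. With $\delta_i=\min_{j\ne i}d_{ij}$, estimate \eqref{fk} gives
\begin{equation}\label{divv}
|\div_{X_i}v_\gamma|\lesssim k\,\pi(\gamma)\,\frac{|y_k|}{\delta_i}.
\end{equation}

\emph{First case: all the legs of the loop are short.} The loop is $(i,i',i)$, and $(i_0,\dots,i_p)$ has a long leg. By Lemma \ref{sums}, the contribution of these paths is at most a constant times
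\[
\mathcal T_1=\sum_{i\ne j}1_{\{d_{ij}<D\}}\,m(d_{ij})^2(1+s_i).
\]
In each term, $s_i$ only involves particles other than $j$. Hence \eqref{int} gives $Q_t[1_G\mathcal T_1]\lesssim N^2R^6d_*^{-3}\to0$.

Suppose now that the loop has a long leg. It then has at least two, because the ends of a long leg cannot be joined by short legs. Let $j=i_{k-1}$, and let $y_q$ be a longest leg with $p<q<k$. The legs of the loop add up to zero, so
\begin{equation}\label{longest}
|y_q|\ge\max\Big(D,\frac{d_{ij}}k\Big)\ge\frac{D+d_{ij}}{2k}.
\end{equation}

\emph{Second case: $q\ge2$.} We fix $i,j,k,p,q$ and bound $m(|y_q|)$ by means of \eqref{longest}. The $k-2$ legs other than $y_q$ and $y_k$ form at most three chains. Each chain has one end at $i$ or $j$ and the other end free. By \eqref{rows}, the sum of their weights over the free particles is $O(\sigma\theta^{k-3})$. The remaining factors are polynomial in $k$. The contribution of these paths is therefore at most a constant times
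\[
\mathcal T_2=\sigma R^6\sum_{i\ne j}\frac1{\delta_i\,d_{ij}^2(D+d_{ij})^3}.
\]
We use $\delta_i^{-1}\le D^{-1}+\sum_{l\ne i}d_{il}^{-1}1_{\{d_{il}<D\}}$ and distinguish $l=j$ from $l\ne j$. This gives
\[
Q_t[1_G\mathcal T_2]\lesssim\sigma N^2R^6\big(D^{-3}+\ell D^{-3}+N\big)\lesssim N^2R^3\,\sigma\theta'\longrightarrow0.
\]

\emph{Third case: $q=1$.} Then $p=0$, and $l=i_{k-2}$ differs from $i$ and $j$. We bound $a(|y_1|)$ by means of \eqref{longest} and use $\delta_i\ge d_*$. The sum over $i_1,\dots,i_{k-3}$ gives a factor $\theta^{k-3}$. The contribution of these paths is at most a constant times
\[
\mathcal T_3=\frac{R^6}{Nd_*}\sum_{i,j,l\text{ distinct}}\frac1{d_{ij}^2(D+d_{ij})^2\,d_{jl}^3}.
\]
Finally, $Q_t[1_G\mathcal T_3]\lesssim N^2R^6\ell/(d_*D)\to0$.
\end{proof}

\section{Comparison with the product law}\label{s4}
If $X(0)\in G$, equation \eqref{ode} has a unique solution until it leaves $G$. Along this solution we set
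\[
L(t)=\sum_i\log\frac{\rho_0(X_i(0))}{\rho_t(X_i(t))}-\int_0^t\div U(X(s))\,ds.
\]
For $M\ge1$, let $\tau=\tau_M$ be the first time in $[0,T]$ at which $X\notin G$ or $|L|=M$. We set $\tau=\infty$ if there is no such time. If $X(0)\notin G$, we set $\tau=0$ and $L(0)=0$. For fixed $N$ the divergence is bounded along the stopped trajectory, so $\rho_t(X_i(t))$ remains positive up to $\tau\wedge T$.

Let $E_{M,t}$ be the image of $\{\tau_M>t\}$ by the flow at time $t$. On this set we regard $L(t)$ as a function of $X(t)$. By Liouville's formula, for every measurable $f\ge0$,
\begin{equation}\label{liouville}
\E[f(X(t));\,\tau>t]=Q_t\big[1_{E_{M,t}}\,e^{L(t)}f\big]\le e^MQ_t[1_Gf].
\end{equation}

\begin{prpstn}\label{tight}
There is a constant $C$, depending only on $\rho_0$ and $T$, such that for every $M\ge1$
\[
\limsup_{N\to\infty}\P(\tau_M\le T)\le\frac CM.
\]
\end{prpstn}
This follows from Lemmas \ref{exit} and \ref{gronwall} below and Markov's inequality. In their proofs $M$ is fixed.

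\subsection{Control of the configuration}
\begin{lmm}\label{exit}
We have $Q_t[1_G]\to1$ for all $t\le T$, and $\P(\tau\le T,\ X(\tau)\notin G)\to0$.
\end{lmm}
\begin{proof}
The set $G$ is defined by the inequalities $h_\alpha>1$, where $h_\alpha$ runs over the Lipschitz functions
\[
d_{ij}/d_*,\qquad\max(d_{ij},d_{il})/D,\qquad3-2N^{-1/5}\tilde s_i.
\]
Under $Q_t$ and given $X_i$, the quantity $\tilde s_i$ is a sum of independent terms with values in $[0,N^{1/11}]$, and its mean is $O(1)$. Hence $Q_t[\exp(N^{-1/11}\tilde s_i)]\lesssim1$. It follows that
\begin{equation}\label{static}
\sum_\alpha Q_t[1_{\{h_\alpha\le2\}}]\lesssim N^2d_*^3+N^3D^6+Ne^{-N^{6/55}/2}\longrightarrow0.
\end{equation}
This proves the first claim.

If the solution leaves $G$ at time $\tau$, either some $h_\alpha$ is at most $2$ initially, or some $h_\alpha$ goes from $2$ to $1$ during $[0,\tau]$. The first event is controlled by \eqref{static}. By \eqref{liouville}, the second has probability at most
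\[
e^M\int_0^T\sum_\alpha Q_t\big[1_G1_{\{h_\alpha\le2\}}|\dot h_\alpha|\big]\,dt,
\]
where $\dot h_\alpha$ is the derivative along \eqref{ode}. We apply Proposition \ref{relative} to the three families. The first contributes $O(N^2d_*^3)$ to the integrand, since $s_i$ does not involve the partner of $i$. The second contributes
\[
O(N^3D^5N^{-1/3}\ell^4)=O(N^{-2/33}\ell^4).
\]
For the third, $|\dot h_\alpha|\lesssim ND^{-3}$, and the exponential bound in \eqref{static} is sufficient.
\end{proof}

\subsection{Control of the density}
We introduce the kernel
\[
\kappa_t(x,y)=\xi_t(x)\cdot\big(K(x-y)-u_t(x)\big).
\]
By \eqref{int}, its norm in $L^2(\rho_t\otimes\rho_t)$ is bounded on $[0,T]$ by a constant $C_0$. Its mean in $y$ vanishes because $u_t=K*\rho_t$. Its mean in $x$ vanishes because $K$ and $u_t$ are divergence free. Thus $\kappa_t\in H_t\otimes H_t$.

By \eqref{TS}, the derivative of $\log\rho_t(X_i(t))$ is $\xi_t(X_i)\cdot(\dot X_i-u_t(X_i))$. With \eqref{ri}, we obtain for $t<\tau$
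\begin{equation}\label{Ldot}
\dot L=-I^N(\kappa_t)+e^N,\qquad e^N=\frac1N\sum_i(\xi_t\cdot u_t)(X_i)-\sum_i\xi_t(X_i)\cdot r_i-\div U.
\end{equation}
The function $\xi_t\cdot u_t$ is bounded in $H_t$. Hence the first term of $e^N$ is $O(N^{-1/2})$ in $L^2(Q_t)$. Propositions \ref{remainder} and \ref{divergence} and inequality \eqref{liouville} then give
\begin{equation}\label{error}
\E\int_0^{\tau\wedge T}|e^N|\,dt\longrightarrow0.
\end{equation}

\begin{lmm}\label{gronwall}
We have $\limsup_N\E|L(\tau\wedge T)|\le C$, where $C$ does not depend on $M$.
\end{lmm}
\begin{proof}
Let $\beta=1/(4C_0)$ and $J_t=\min(|I^N(\kappa_t)|,e^M)$. By \eqref{liouville} and Lemma \ref{quadratic},
\[
\E\big[|I^N(\kappa_t)|-J_t;\,\tau>t\big]\le e^MQ_t\big[e^{-M}I^N(\kappa_t)^2\big]\le2C_0^2.
\]
Next, we use $\beta J_t\le L(t)+e^{\beta J_t-L(t)}$ and the equality in \eqref{liouville}. With $z_N(t)=\E|L(\tau\wedge t)|$, this gives
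\[
\beta\,\E[J_t;\,\tau>t]\le z_N(t)+Q_t[e^{\beta J_t}].
\]
For each $t$, the variable $e^{\beta J_t}$ is a bounded continuous function of $I^N(\kappa_t)$. Lemma \ref{quadratic} therefore yields $\lim_NQ_t[e^{\beta J_t}]\le3$. Since $J_t\le e^M$, dominated convergence applies to the integral in time. We deduce from \eqref{Ldot} and \eqref{error} that, for all $t\le T$,
\[
z_N(t)\le4C_0\int_0^tz_N(s)\,ds+(12C_0+2C_0^2)T+o(1).
\]
Only the term $o(1)$ depends on $M$. We conclude by Gronwall's lemma.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s5}
The assertion on existence and disjointness follows from Proposition \ref{tight}, by letting $M$ tend to infinity. The next lemma treats regular test functions.

\begin{lmm}\label{linear}
Let $t\le T$, $\psi\in C^1_b(\R^3)$ and $\psi_s=P_{s,t}\psi$. Then
\[
\E\Big[\sup_{s\le t}\big|\langle\eta^N_s,\psi_s\rangle-\langle\eta^N_t,\psi\rangle\big|;\,\tau_M>t\Big]\lesssim e^MN^{-1/2}\|\psi\|_{C^1_b}.
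\]
\end{lmm}
\begin{proof}
By Appendix \ref{appA}, $\psi_s$ is bounded in $C^1_b$ and $\int\psi_s\rho_s$ is constant in $s$. We set
\[
b_s(x,y)=\nabla\psi_s(x)\cdot\big(K(x-y)-u_s(x)\big)+\mathcal A_s\psi_s(y).
\]
Both terms have mean zero in $y$. An integration by parts shows that the mean in $x$ of the first term is $-\mathcal A_s\psi_s(y)$. Hence $b_s\in H_s\otimes H_s$, with norm $O(\|\psi\|_{C^1_b})$. Equations \eqref{dual} and \eqref{ri} give, for $s<\tau$,
\[
\sqrt N\,\frac d{ds}\langle\eta^N_s,\psi_s\rangle=I^N(b_s)+\frac1N\sum_i(\mathcal A_s\psi_s-u_s\cdot\nabla\psi_s)(X_i)+\sum_i\nabla\psi_s(X_i)\cdot r_i.
\]
By Lemma \ref{quadratic} and Proposition \ref{remainder}, the right-hand side is $O(\|\psi\|_{C^1_b})$ in $L^1(1_GQ_s)$. We integrate in time and use \eqref{liouville}.
\end{proof}

For any $\varphi\in L^2(\rho_t)$, inequality \eqref{liouville} and the independence of the initial positions give
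\[
\E\big[\langle\eta^N_t,\varphi\rangle^2;\,\tau_M>t\big]+\E\langle\eta^N_0,P_{0,t}\varphi\rangle^2\lesssim e^M\|\varphi\|^2_{L^2(\rho_t)}.
\]
The space $C^1_b$ is dense in $L^2(\rho_t)$. By Lemma \ref{linear}, the difference in \eqref{main}, restricted to $\{\tau_M>t\}$, thus tends to zero in $L^1$ for every $M$. Proposition \ref{tight} yields \eqref{main}. The convergence in law follows from the classical central limit theorem at time $0$.\qed

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}\label{s6}
We fix $t\le T$ and an orthonormal basis $(\psi^a)_{a\ge1}$ of $H_t$ made of functions in $C^1_b$. For a configuration $X$, we set
\[
\zeta^N_n(X)=\Big(N^{-1/2}\sum_i\psi^a(X_i)\Big)_{a\le n}\in\R^n.
\]

\subsection{Reduction to finitely many observables}
\begin{prpstn}\label{cylinder}
For every $\varepsilon>0$ there exist $n$ and $f\in C_b(\R^n)$ such that
\[
\limsup_{N\to\infty}\|F^N_t-f(\zeta^N_n)\,Q_t\|\le\varepsilon.
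\]
\end{prpstn}
\begin{proof}
\emph{Step 1.} We claim that for $M\ge2$
\begin{equation}\label{backward}
\limsup_NQ_t[1-1_{E_{M,t}}]\lesssim1/M.
\end{equation}
The velocities are linear in $g$. Hence $X(t-s)$ and $\rho_{t-s}$ solve \eqref{ode} and \eqref{TS} with $g$ replaced by $-g$. Since $\rho_t\in C^2_c$, Proposition \ref{tight} applies to this reversed system with initial law $Q_t$. The corresponding function is $\tilde L(s)=L(t-s)-L(t)$. Suppose that the reversed trajectory stays in $G$ and that $|\tilde L|<M/2$ on $[0,t]$. Then $|L(s)|=|\tilde L(t-s)-\tilde L(t)|<M$ on $[0,t]$, so its starting point belongs to $E_{M,t}$. This proves \eqref{backward}.

\emph{Step 2.} We claim that there are polynomials $p_n$ on $\R^n$ such that, for every $M$,
\begin{equation}\label{poly}
\lim_{n\to\infty}\limsup_NQ_t\big[1_{E_{M,t}}\min\big(1,|L(t)-p_n(\zeta^N_n)|\big)\big]=0.
\end{equation}
Let $\psi^a_s=P_{s,t}\psi^a$. Let $\alpha_{ab}(s)$ be the coefficients of $(P_{s,t}^{-1}\otimes P_{s,t}^{-1})\kappa_s$ in the basis $\psi^a\otimes\psi^b$, and set
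\[
\kappa^n_s=\sum_{a,b\le n}\alpha_{ab}(s)\,\psi^a_s\otimes\psi^b_s.
\]
The operators $P_{s,t}$ and their inverses are uniformly bounded. Hence the norm of $\kappa_s-\kappa^n_s$ in $H_s\otimes H_s$ is uniformly bounded and tends to zero for each $s$. By \eqref{Ldot}, \eqref{error}, \eqref{liouville} and Lemma \ref{quadratic},
\[
\lim_n\limsup_N\E\Big[\Big|L(t)+\int_0^tI^N(\kappa^n_s)(X(s))\,ds\Big|;\,\tau_M>t\Big]=0.
\]
On the other hand,
\[
I^N(\psi^a_s\otimes\psi^b_s)(X(s))=\langle\eta^N_s,\psi^a_s\rangle\langle\eta^N_s,\psi^b_s\rangle-\frac1N\sum_i(\psi^a_s\psi^b_s)(X_i(s)).
\]
By Lemma \ref{linear}, the product of brackets may be replaced by $\langle\eta^N_t,\psi^a\rangle\langle\eta^N_t,\psi^b\rangle$. By \eqref{liouville}, the last average may be replaced by $\int\psi^a_s\psi^b_s\rho_s$. After integration in $s$, both errors tend to zero in probability on $\{\tau_M>t\}$. We therefore take
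\[
p_n(z)=-\sum_{a,b\le n}\int_0^t\alpha_{ab}(s)\Big(z_az_b-\int\psi^a_s\psi^b_s\rho_s\Big)ds.
\]
Since $L(t)>-M$ on $E_{M,t}$, the equality in \eqref{liouville} gives \eqref{poly}.

\emph{Step 3.} Let $M\ge M_0\ge2$ and $f=\exp(p_n\wedge M_0)$. By \eqref{liouville},
\[
1_{E_{M_0,t}}e^{L(t)}Q_t\le1_{E_{M,t}}e^{L(t)\wedge M_0}Q_t\le F^N_t,
\]
and the first measure has mass $\P(\tau_{M_0}>t)$. Consequently,
\begin{multline*}
\|F^N_t-f(\zeta^N_n)Q_t\|\le\P(\tau_{M_0}\le t)+e^{M_0}Q_t[1-1_{E_{M,t}}]\\
+e^{M_0}Q_t\big[1_{E_{M,t}}\min\big(1,|L(t)-p_n(\zeta^N_n)|\big)\big].
\end{multline*}
We choose $M_0$, then $M$, then $n$, using Proposition \ref{tight}, \eqref{backward} and \eqref{poly}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $W$ be the centred Gaussian process indexed by $H_t$ whose covariance is the scalar product. Let $(e_j)$ be an orthonormal eigenbasis of $k_t$, and set
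\[
Z=\exp\Big(c_t+\frac12\sum_j\lambda_j\big(W(e_j)^2-1\big)\Big)=\prod_j\sqrt{1-\lambda_j}\;e^{\lambda_jW(e_j)^2/2}.
\]
Since $\sum_j\lambda_j^2<\infty$, Kakutani's theorem on product measures \cite{Kakutani} shows that $\E Z=1$. Under the probability with density $Z$, the $W(e_j)$ are independent centred Gaussian variables of variance $(1-\lambda_j)^{-1}$. In other words, $W$ then has covariance $C_t$.

Let $\varepsilon,n,f$ be as in Proposition \ref{cylinder}, and write $\zeta_n=(W(\psi^a))_{a\le n}$. Take $n'\ge n$ and a continuous function $\varphi$ on $\R^{n'}$ with $|\varphi|\le1$. Theorem \ref{thm1} and the classical central limit theorem give
\[
\int\varphi(\zeta^N_{n'})\,dF^N_t\to\E[Z\varphi(\zeta_{n'})],\qquad Q_t[f(\zeta^N_n)\varphi(\zeta^N_{n'})]\to\E[f(\zeta_n)\varphi(\zeta_{n'})].
\]
Taking the supremum over $n'$ and $\varphi$, we obtain
\begin{equation}\label{Zf}
\E|Z-f(\zeta_n)|\le\varepsilon.
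\end{equation}
The weight in Theorem \ref{thm2} is $Z^N_A=\min\{A,\exp(c_t+\frac12I^N(k_t))\}$. The joint convergence in Lemma \ref{quadratic} gives
\[
Q_t\big[|Z^N_A-f(\zeta^N_n)|\big]\longrightarrow\E|\min(A,Z)-f(\zeta_n)|\le\varepsilon+\E(Z-A)_+.
\]
Hence $\limsup_N\|F^N_t-Z^N_AQ_t\|\le2\varepsilon+\E(Z-A)_+$. We let $\varepsilon\to0$ and then $A\to\infty$.\qed

\subsection{Proof of Corollary \ref{cor}}
We keep $\varepsilon$ and $f$ as above, and drop the index $n$ from $\zeta^N_n$ and $\zeta_n$.

(i) Let $\hat\zeta^N$ be obtained from $\zeta^N$ by omitting the first $n=o(N)$ terms of the sum. Then $\zeta^N-\hat\zeta^N\to0$ in $L^2(Q_t)$, so that $\limsup_N\|F^N_t-f(\hat\zeta^N)Q_t\|\le\varepsilon$. The marginal of $f(\hat\zeta^N)Q_t$ on the first $n$ variables is a constant multiple of $\rho_t^{\otimes n}$. This constant differs from $1$ by at most $\varepsilon+o(1)$. The distance in (i) is therefore at most $2\varepsilon+o(1)$.

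(ii) We have $Q_t[|f(\zeta^N)-1|]\to\E|f(\zeta)-1|$. We conclude by Proposition \ref{cylinder} and \eqref{Zf}.

(iii) By Proposition \ref{remainder}, Lemma \ref{exit} and symmetry, $\sqrt N\,r_1\to0$ in probability under $Q_t$. We apply the central limit theorem to \eqref{ri}, conditionally on $X_1$. Under $Q_t$, the triple
\[
\big(X_1,\ \sqrt N(U_1-V_N-u_t(X_1)),\ \zeta^N\big)
\]
converges in law to $(x,W(K_x),\zeta)$, where $x$ has law $\rho_t$ and is independent of $W$. Let $\varphi$ be continuous with $|\varphi|\le1$. By Proposition \ref{cylinder} and \eqref{Zf}, the expectation of $\varphi$ at the couple in (iii) differs from $\E[Z\varphi(x,W(K_x))]$ by at most $2\varepsilon+o(1)$. This is the claim, because $W$ has covariance $C_t$ under the density $Z$.\qed

\appendix
\section{The limit equation and its linearization}\label{appA}
For $\rho_0\in L^1\cap L^\infty$ with compact support, system \eqref{TS} has a unique global solution in this class. It is given by $\rho_t=\rho_0\circ Y_t^{-1}$, where $Y_t$ is the volume preserving flow of $u$, see \cite{Hofer,Mecherbet,HS}. Since $K$ and $\nabla K$ are locally integrable, $u_t$ is bounded in $C^1_b$. For our initial data, $\rho_t$ is then bounded in $C^1_b$ on $[0,T]$, with support in a fixed ball. The formula $\nabla^2u=\nabla K*\nabla\rho$ shows in turn that $u_t$ and $\rho_t$ are bounded in $C^2_b$. A nonnegative function satisfies $|\nabla\rho_t|^2\le2\|\nabla^2\rho_t\|_\infty\rho_t$, and so $\int|\xi_t|^2\rho_t\lesssim1$.

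We have $\mathcal A_s\psi(y)=\int\kappa_s(x,y)\psi(x)\rho_s(x)\,dx$. In terms of $\varphi_s=\psi_s\circ Y_s$, equation \eqref{dual} means
\begin{equation}\label{lagrangian}
\partial_s\varphi_s=\mathcal B_s\varphi_s,\qquad\mathcal B_s\varphi(y)=\int\kappa_s(Y_sx,Y_sy)\varphi(x)\rho_0(x)\,dx.
\end{equation}
The operators $\mathcal B_s$ on $L^2(\rho_0)$ have Hilbert--Schmidt norm at most $C_0$. They vanish on constants and take values in $H_0$. Composition with $Y_s$ is unitary from $L^2(\rho_s)$ onto $L^2(\rho_0)$. Hence $P_{s,t}$ fixes constants and preserves means, and both $P_{s,t}$ and its inverse have norm at most $e^{C_0T}$. By Duhamel's formula, $P_{s,t}$ is the sum of a unitary operator and a Hilbert--Schmidt operator. It follows that $\mathrm{Id}-C_t^{-1}$ is Hilbert--Schmidt.

Finally, $\mathcal A_s$ is bounded from $C_b$ to $C^1_b$ and depends continuously on $s$. Therefore \eqref{lagrangian} is also a linear differential equation in $C^1_b$. For $\psi\in C^1_b$, the solution of \eqref{dual} is thus classical, and $\|\psi_s\|_{C^1_b}\lesssim\|\psi\|_{C^1_b}$.

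\begin{rmrk}\label{nontrivial}
We have $C_t\ne\mathrm{Id}$ for small $t>0$. Indeed, identify $H_t$ with $H_0$ through $Y_t$. The kernels of the $\mathcal B_s$ are bounded in $L^2$ and converge almost everywhere as $s\to0$. Hence $(C_t-\mathrm{Id})/t$ converges weakly to $-(\mathcal B_0+\mathcal B_0^*)$. On $\{\rho_0>0\}^2$, the kernel of $\mathcal B_0+\mathcal B_0^*$ equals $(\xi_0(x)+\xi_0(y))\cdot K(x-y)$ up to a locally bounded function. It is unbounded near any point of the diagonal where $\xi_0\ne0$, so it is not zero.
\end{rmrk}

\section{Quadratic statistics of independent variables}\label{appB}
\begin{lmm}\label{quadratic}
Let $k\in H_t\otimes H_t$. Let $\mu_j$ and $e_j$ be the eigenvalues and orthonormal eigenfunctions of its symmetric part. Let $W$ be the centred Gaussian process on $H_t$ whose covariance is the scalar product, and let $\chi=\sum_j\mu_j(W(e_j)^2-1)$. Then:
\begin{enumerate}
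\item[(a)] $Q_t[I^N(k)^2]\le2\|k\|^2_{H_t\otimes H_t}$.
\item[(b)] Under $Q_t$, the variable $I^N(k)$ converges in law to $\chi$. This holds jointly with the convergence of $N^{-1/2}\sum_i\psi(X_i)$ to $W(\psi)$ for finitely many $\psi\in H_t$.
\item[(c)] If $\beta>0$ and $4\beta\|k\|_{H_t\otimes H_t}\le1$, then $\E e^{\beta|\chi|}\le3$.
\end{enumerate}
\end{lmm}
\begin{proof}
These facts are classical, see \cite[Section 12.3]{vdV} for (a) and (b). Terms of $I^N(k)$ associated with different unordered pairs are orthogonal, which gives (a). We have
\[
I^N(e_j\otimes e_j)=\Big(N^{-1/2}\sum_ie_j(X_i)\Big)^2-\frac1N\sum_ie_j(X_i)^2.
\]
This gives (b) for kernels of finite rank, and (a) extends it to all kernels. For $|x|\le1/4$ we have $-x-\frac12\log(1-2x)\le2x^2$. Therefore $\E e^{\pm\beta\chi}\le\exp(2\beta^2\sum_j\mu_j^2)\le e^{1/8}$, which proves (c).
\end{proof}

\end{document}
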